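\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\p{\partial}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\mcg{\mathcal G}
\def\mco{\mathcal O}
\def\teta{\tilde\eta}
\def\ha{\frac12}

\begin{document}
\title[Lens Rigidity of Spacetimes]{Lens Rigidity of Time-Dependent Asymptotically Anti-de Sitter Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth asymptotically anti-de Sitter spacetime of dimension at least four is determined near infinity, up to isometry, by the renormalized lens data of its spacelike geodesics. No symmetry, analyticity or field equation is assumed, and the curvature at infinity may vary. We then continue the isometry through regions swept out by hypersurfaces that are convex in two spacelike directions. This applies to the whole exterior of a Schwarzschild--anti-de Sitter black hole and to its small, compactly supported, time-dependent perturbations.
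\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Asymptotically anti-de Sitter spacetimes are the Lorentzian relatives of asymptotically hyperbolic manifolds. Let $X$ be a smooth manifold with boundary of dimension $n+1$, not necessarily compact, with a fixed boundary defining function $\rho$. We call $(X,g)$ a \emph{conformally compact spacetime} (CCS) if $g$ is a Lorentzian metric in the interior, $\rho^2g$ extends to a smooth Lorentzian metric on $X$, and
\[
\kappa^2=(\rho^2g)^{-1}(d\rho,d\rho)\big|_{\p X}>0 .
\]
Then $\rho^2g$ induces a Lorentzian metric $g_\p$ on $\p X$, and the curvature of $g$ tends to $-\kappa(y)^2$ at $y\in\p X$. The asymptotically anti-de Sitter case is that of constant $\kappa$. Put $a=1/\kappa$. Coordinates $z=(x,y)$ near a boundary point are \emph{adapted} if $x=\rho+O(\rho^2)$ and
\[
\bar g:=x^2g=a(y)^2dx^2+g_\p+O(x).
\]

Let $\gamma$ be a unit speed spacelike geodesic, with momentum $g(\dot\gamma,\cdot)=\xi\,dx+\eta\cdot dy$. We say that $\gamma$ \emph{reaches infinity} if, as $t\to+\infty$, we have $x\to0$ and the limits
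\begin{equation}\label{limits}
y_+=\lim y,\qquad \eta_+=\lim\,(\eta+\log x\,\p_ya),\qquad \tau_+=\lim\,(t+a(y)\log x)
\end{equation}
exist. It is \emph{anchored} if $\gamma(-t)$ also reaches infinity, with limits $(y_-,\eta_-,\tau_-)$. Its renormalized length is then $\mathcal L=\tau_++\tau_-$, and its \emph{lens datum} is $(y_-,\eta_-,y_+,\eta_+,\mathcal L)$. For a family of geodesics parametrized by their endpoints, the lens data contain the same information as the function $\mathcal L(y_-,y_+)$; see \eqref{firstvar}.

In the AdS/CFT correspondence these lengths are associated with the two-point functions of operators of large dimension. Porrati and Rabadan \cite{PR} raised the problem of reconstructing the spacetime from them, and gave examples where this is impossible. The Riemannian analogue has been studied extensively. On compact manifolds of dimension at least three, Stefanov, Uhlmann and Vasy \cite{SUV2}, building on \cite{UV,SUV1}, proved rigidity near a strictly convex boundary point, and globally under a convex foliation condition. On asymptotically hyperbolic manifolds, Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU} recovered the Taylor series of the metric at infinity, and proved rigidity for analytic metrics and for nonpositively curved deformations. Lefeuvre \cite{Le} treated negatively curved surfaces, Humbert and Mu\~noz-Thon \cite{HM} a fixed conformal class, and Eptaminitakis and Graham \cite{EG} the local X-ray transform of functions under an evenness condition.

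Less is known in Lorentzian signature. Rigidity theorems for geodesic data have been obtained for surfaces \cite{ADH}, analytic metrics \cite{LOY} and stationary metrics \cite{UYZ,St}. Reconstruction from other holographic data is considered in \cite{EH,BCFK}. To our knowledge it was not known whether anchored geodesics determine a general smooth time-dependent spacetime on any open set.

Two CCS $(X_1,g_1)$ and $(X_2,g_2)$ \emph{have the same infinity over} an open set $\Gamma\subset\p X_1$ if $\Gamma$ is identified with an open subset of $\p X_2$ in such a way that $g_\p$ and $\kappa$ agree. An anchored geodesic of $g_1$ with endpoints in $\Gamma$ is \emph{matched} if some anchored geodesic of $g_2$ has the same lens datum. Our first result is local.

\begin{theorem}\label{local}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be CCS of dimension $n+1\geq4$ with the same infinity over a neighborhood of $p\in\p X_1$. Suppose that all anchored geodesics of $g_1$ contained in some neighborhood of $p$ are matched. Then there is a diffeomorphism $\Psi$ between neighborhoods of $p$ in $X_1$ and in $X_2$, equal to $\operatorname{id}+O(x^2)$ in adapted coordinates, such that $\Psi^*g_2=g_1$.
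\end{theorem}

Some geometric condition is needed to go further inside. We call an open set $U\subset X$ \emph{swept} if there is a smooth proper function $\psi:U\to[0,c_*)$, $c_*\leq\infty$, with the following properties. It has no critical points, $\p_x\psi>0$ on $U\cap\p X$, and every interior point $z\in U$ carries a spacelike $2$-plane $\Pi_z\subset\ker d\psi(z)$ such that
\begin{enumerate}
\item[(a)] $\nabla^2\psi$ is negative definite on $\Pi_z$;
\item[(b)] each unit speed geodesic with $\dot\gamma(0)\in\Pi_z$ is anchored, and its endpoints and all $\gamma(t)$, $t\neq0$, lie in $\{\psi<\psi(z)\}$.
\end{enumerate}
The level sets of $\psi$ may have any causal type.

\begin{theorem}\label{global}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be CCS of dimension $n+1\geq4$, and let $U\subset X_1$ be swept. Suppose that they have the same infinity over $U\cap\p X_1$, and that all anchored geodesics of $g_1$ with closure in $U$ are matched. Then there is a local diffeomorphism $\Psi:U\to X_2$, equal to the identity on $U\cap\p X_1$, such that $\Psi^*g_2=g_1$.
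\end{theorem}

Nothing is assumed about the convexity, completeness or causal structure of $g_2$. For an example, consider the Schwarzschild--anti-de Sitter metric
\[
g_{\mathsf m}=-P\,d\mathsf t^2+P^{-1}dr^2+r^2g_{S^{n-1}},\qquad P=1+r^2-\mathsf m r^{2-n},\quad \mathsf m\geq0,
\]
on $X=\R\times(r_h,\infty]\times S^{n-1}$, with $\rho=1/r$. Here $r_h$ is the positive root of $P$, and $r_h=0$ for anti-de Sitter space, $\mathsf m=0$.

\begin{corollary}\label{bh}
Let $n\geq3$ and let $\mathcal K$ be a compact subset of the interior of $X$. If $g_1=g_{\mathsf m}$ outside $\mathcal K$ and $g_1-g_{\mathsf m}$ is small in $C^2$, then $X$ is swept for $g_1$. Thus Theorem \ref{global} applies with $U=X$.
\end{corollary}

We do not treat spacetimes of dimension three, and we do not claim that the map in Theorem \ref{global} is injective.

Our starting point is an idea that S\'a Barreto and Wang \cite[Section 5]{SW} introduced to construct a high energy parametrix on Riemannian conformally compact manifolds. After the momenta are shifted by $d(\kappa^{-1}\log x)$, the rescaled geodesic flow reaches the boundary in finite time with only logarithmic singularities. (See \cite{MSV} for an earlier version with constant $\kappa$, and \cite{CN} for related results.) We use this shift to define the data, to fix a gauge at infinity, and to show that the X-ray transform of $g_2-g_1$ is quadratically small.

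The second ingredient is a weighted estimate for the X-ray transform of an arbitrary torsion-free connection, which uses only directions close to a $2$-plane. The artificial boundary, exponential weight and parabolic scaling in it come from \cite{UV,SUV1}, and the use of a semiclassical parameter from Vasy \cite{Va}. The restriction on the directions is essential for us, since the level sets of $x$ bend in opposite ways along spacelike and timelike directions. Finally, we combine the two estimates by interpolation, as Stefanov and Uhlmann did in \cite{SU}, and iterate on shrinking domains, as in KAM theory. This replaces the pseudolinearization argument of \cite{SUV2}.

\section{The geodesic flow at infinity}

In this section we show that the limits \eqref{limits} are initial values for a regular system of ordinary differential equations. We then use this system to compare the geodesics of two metrics.

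In adapted coordinates, for $x$ and $\theta=x\eta$ small, the equation $g^{-1}((\xi,\eta),(\xi,\eta))=1$ has one negative root, $\xi=-x^{-1}E(x,y,\theta)$. Here $E$ is a smooth function of $\theta$ and of the matrix $\bar g(x,y)$, and
\[
E(0,y,\theta)=a(y)\big(1-g_\p^{-1}(\theta,\theta)\big)^{1/2}.
\]
With $x$ as parameter, the outgoing geodesics are the trajectories of the Hamiltonian $E/x$. Its $y$-derivative contains the nonintegrable term $x^{-1}\p_ya$. Following \cite{SW}, we add $d(a\log x)$ to the momentum and set
\[
\teta=\eta+\log x\,\p_ya,\qquad \tau=t+a\log x,\qquad
K(x,y,\teta)=\frac{E(x,y,x\teta-x\log x\,\p_ya)-a(y)}{x}.
\]
The shift is symplectic and $dt=\xi\,dx+\eta\cdot dy$ along the geodesic, so
\begin{equation}\label{ode}
\frac{dy}{dx}=\p_{\teta}K,\qquad \frac{d\teta}{dx}=-\p_yK,\qquad \frac{d\tau}{dx}=\teta\cdot\p_{\teta}K-K .
\end{equation}

\begin{lemma}\label{flow}
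Each triple $(y_+,\eta_+,\tau_+)$ belongs to exactly one geodesic that reaches infinity. Reaching infinity is an open condition. The limits depend smoothly, and the closure of the ray continuously, on the initial vector. The limits are unchanged by a change of coordinates of the form $\operatorname{id}+O(x^2)$.
\end{lemma}
\begin{proof}
Since $E-a=O(x)+O(|\theta|^2)$, Taylor's formula shows that $K$ is a smooth function of $(x,x\log x,x\log^2x,y,\teta)$. Thus $K$ remains continuous up to $x=0$ after any number of applications of $x\p_x$, $\p_y$ and $\p_{\teta}$. A geodesic reaches infinity exactly when, for small $x$, it is a solution of \eqref{ode} that is continuous at $x=0$. The usual theorems on existence, uniqueness and dependence on initial values give the first three assertions. A change of coordinates $\operatorname{id}+O(x^2)$ changes $y$, $\teta$ and $\tau$ by $O(x)$, because $\xi=O(1/x)$ and $\eta=O(\log x)$.
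\end{proof}

Apply the first variation formula to a family of anchored geodesics cut off at $x=\eps$, and let $\eps\to0$. This gives
\begin{equation}\label{firstvar}
d\mathcal L=\eta_+\cdot dy_++\eta_-\cdot dy_- .
\end{equation}

Now let $g_1,g_2$ be as in Theorem \ref{local}. We identify neighborhoods of $p$ by adapted coordinates that agree on the boundary. After multiplying both metrics by a constant and changing $y$ affinely, we may assume that
\[
p=0,\qquad\kappa(p)=1,\qquad g_\p(p)=dy_1^2+\dots+dy_{n-1}^2-dy_n^2 .
\]
Since $n\geq3$, the plane $\Pi$ spanned by $\p_{y_1}$ and $\p_{y_2}$ is spacelike. We measure tensors with the hyperbolic metric $\hat g=x^{-2}|dz|^2$.

A unit speed geodesic of $g_1$ is \emph{short} if $\gamma(0)=(b,y_0)$ is within $\eps_0$ of $p$ and $\dot\gamma(0)$ makes an angle less than $\eps_0$ with $\Pi$. Dilate by $1/b$ about $(0,y_0)$. As $\eps_0\to0$, the dilated $\bar g_1$ tends to $dx^2+g_\p(p)$, and the corresponding geodesics of the limit metric are semicircles with $x=1/\cosh t$. Use continuous dependence on bounded time intervals, and \eqref{ode} near the two ends. It follows that, for small $\eps_0$, short geodesics are anchored and
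\begin{equation}\label{short}
|\gamma(t)-(0,y_0)|\leq2b,\qquad |\dot\gamma|_{\hat g}=1+o(1),\qquad -\dot x/x=\tanh t+o(1),
\end{equation}
uniformly in $t\in\R$ as $\eps_0\to0$. The last relation holds with derivatives on bounded intervals. We fix a small $\eps_0$ for which all short geodesics are matched.

For a symmetric $2$-tensor $f$ we write $f[v]=f(v,v)$ and $If(\gamma)=\int f[\dot\gamma]\,dt$.

\begin{lemma}\label{quad}
Let $f=g_2-g_1$, let $\bar f$ be the matrix of $x^2f$, and let $\gamma$ be a short geodesic. If $b$ is small enough, then
\[
|If(\gamma)|\leq C\eps^2,\qquad\text{where}\quad \eps=b\sup_\gamma\big(x^{-1}|\bar f|+x^{-1}|\p_y\bar f|+|\p_x\bar f|\big).
\]
\end{lemma}
\begin{proof}
Note that $\eps\leq Cb$, since $\bar f=0$ at $x=0$. Parametrize the matching geodesic $\tilde\gamma$ so that it has the same $\tau_+$ as $\gamma$. It then has the same $\tau_-$ as well. We work in the dilated coordinates, in which the limits of the two geodesics still agree. In these coordinates $|\bar f|+|\p_y\bar f|\leq\eps x$ and $|\p_x\bar f|\leq\eps$ along $\gamma$.

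Consider one end, in the region $x\leq x_0$, with $x_0$ small and fixed. Along $\gamma$ the two Hamiltonians satisfy
\[
|K_1-K_2|+|\p_y(K_1-K_2)|\leq C\eps,\qquad |\p_{\teta}(K_1-K_2)|\leq C\eps x .
\]
By Gronwall's inequality the two solutions of \eqref{ode} differ by $O(\eps x)$. The first equation then shows that their $y$-components differ by $O(\eps x^2)$. So at equal values of $x$ the times differ by $O(\eps x)$, and the velocities $\dot z=x\bar g^{-1}(-E,\theta)$ differ by $O(\eps x^2)$. As $|\dot z|+|\ddot z|\leq Cx$, at equal times we get
\begin{equation}\label{close}
|\gamma-\tilde\gamma|+|\dot\gamma-\dot{\tilde\gamma}|\leq C\eps x^2 .
\end{equation}
The geodesic spends a bounded time in $x\geq x_0$, and there the Christoffel symbols differ by $O(\eps)$ along $\gamma$. Hence \eqref{close} holds for all $t$.

Both geodesics have unit speed, so $f[\dot\gamma]=g_2[\dot\gamma]-g_2[\dot{\tilde\gamma}]$. Integrate over $[-t_1,t_1]$, and expand the $g_2$-energy about $\tilde\gamma$ in the direction $\gamma-\tilde\gamma$. Since $\tilde\gamma$ is a geodesic of $g_2$, the linear term reduces to boundary terms. These are $O(\eps x(\pm t_1))$ and tend to zero as $t_1\to\infty$. By \eqref{close} the remainder is at most $C\int\eps^2x^2\,dt\leq C\eps^2$.
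\end{proof}

\section{The semiclassical metric and the function spaces}\label{spaces}

Here we state the linear estimate, in a form that applies both at infinity and in the interior. Its proof occupies Sections \ref{model} and \ref{general}.

Let $(M,\hat g)$ be Euclidean or hyperbolic space of dimension $n+1\geq3$, and let $J=(0,\infty)$ or $J=(0,3)$. Let $\nabla$ be a torsion-free connection and $\phi$ a function on an open set $M_0\subset M$. Put $\Omega=\{\phi\in J\}$, and let $\mcg$ be an open subset of the bundle
\[
\{(z,\omega):\ z\in\Omega,\ |\omega|=1,\ d\phi(\omega)=0\},
\]
with the measure $dz\,d\omega$ induced by $\hat g$. We identify $(z,\omega)$ with the maximal $\nabla$-geodesic $\gamma$ in $\Omega$ such that $\dot\gamma(0)=\omega$. We assume, for some $A\geq1$:
\begin{enumerate}
\item[(A1)] $M_0$ contains the unit neighborhood of $\Omega$. On $M_0$ the tensors $\nabla-\hat\nabla$ and $d\phi$ are bounded together with all covariant derivatives, and $|d\phi|\geq1/A$.
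\item[(A2)] For each $z_0\in\Omega$ there is a $2$-plane $\Pi\subset\ker d\phi(z_0)$ such that $\mcg$ contains all points of the bundle within distance $1/A$ of the unit circle of $\Pi$.
\item[(A3)] Each $\gamma\in\mcg$ satisfies $1/A\leq|\dot\gamma|\leq A$ and $\operatorname{sgn}(t)\frac{d}{dt}\phi(\gamma(t))\geq\min(|t|,1)/A$.
\end{enumerate}
In particular $\nabla^2\phi[\omega]\geq1/A$ on $\mcg$. Constants will depend only on $A$ and the bounds in (A1).

Let $F(s)=s-s^{-1}$ if $J=(0,\infty)$, and $F(s)=(3-s)^{-1}-s^{-1}$ if $J=(0,3)$. For a large parameter $N$ define
\[
\Phi=NF(\phi),\qquad h=\frac1{NF'(\phi)},\qquad G=d\Phi^2+h^{-1}\hat g .
\]
The function $1/F'$ is bounded with all its derivatives, and $|F''|\leq2(F')^{3/2}$. Thus $\sqrt{F'}$ is bounded below and is a Lipschitz function of $F$, so that
\begin{equation}\label{slow}
h(z)/h(z')\leq C\big(1+|\Phi(z)-\Phi(z')|\big)^2 .
\end{equation}

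Given $z_0\in\Omega$, let $w_1,\dots,w_n$ be the $\hat g$-normal coordinates at $z_0$ that correspond to an orthonormal basis of $\ker d\phi(z_0)$. With $h_0=h(z_0)$, the \emph{chart at $z_0$} is
\[
Z=(Z_0,Z')=\big(\Phi-\Phi(z_0),\,h_0^{-1/2}w\big).
\]
Let $\alpha$ be the restriction of $\nabla^2\phi$ to $\ker d\phi(z_0)$, and let $\nabla^\alpha$ be the connection whose geodesics solve $\ddot Z_0=\alpha[\dot Z']$, $\ddot Z'=0$. It is flat, with affine coordinates $(Z_0-\ha\alpha[Z'],Z')$.

\begin{lemma}\label{charts}
For large $N$ the chart covers any given ball in $\R^{n+1}$. On that ball
\[
h/h_0-1,\qquad h_0^{-1}\hat g-|dZ'|^2,\qquad G-|dZ|^2,\qquad \nabla-\nabla^\alpha
\]
tend to zero in $C^\infty$ as $N\to\infty$, uniformly in $z_0$.
\end{lemma}
\begin{proof}
By (A1), $(\phi,w)$ are coordinates on a ball of fixed radius about $z_0$, in which $\hat g$ and $\nabla$ are bounded in $C^\infty$. We have $d\phi=h\,dZ_0$ and $dw=h_0^{1/2}dZ'$. Since $h$ and all its $\phi$-derivatives are $O(1/N)$, so are $\p_{Z_0}\log h=\p_\phi h$ and its derivatives. This gives the first three limits. The last follows from
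\[
\nabla^2Z'=h_0^{-1/2}\nabla^2w=O(h_0^{1/2}),\qquad
\nabla^2Z_0=h^{-1}\nabla^2\phi-(\p_\phi h)\,dZ_0^2=\alpha+o(1).\qedhere
\]
\end{proof}

So $(\Omega,G)$ is complete and has bounded geometry, uniformly in $N$. For $|s|\leq1$ let $\|\cdot\|_s$ be the norm of its Sobolev space $H^s$ of tensors, obtained from $L^2$ and $H^1$ by duality and interpolation. Multiplication by $\chi$ has norm at most $C\|\chi\|_{C^1}$. For tensors supported in a given ball of a chart, $\|\cdot\|_s$ is equivalent to the Euclidean norm, with absolute constants once $N$ is large. If the functions $\chi_j$ are bounded in $C^1$ and their supports have bounded overlap, then
\begin{equation}\label{orth}
\sum\|\chi_ju\|_s^2\leq C\|u\|_s^2,\qquad \Big\|\sum\chi_ju_j\Big\|_s^2\leq C\sum\|u_j\|_s^2 .
\end{equation}
These facts are clear for $s=0,1$, and follow in general by duality and interpolation.

Let $d^s$ be the symmetrized covariant derivative of $\nabla$. For symmetric $2$-tensors $u$ and one-forms $v$ set
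\[
Tu(z,\omega)=h(z)^{-n/4}e^{\Phi(z)}I(e^{-\Phi}u)(\gamma),\qquad Dv=e^\Phi d^s(e^{-\Phi}v).
\]
Then $D:H^{1/2}\to H^{-1/2}$ is bounded, and $TDv=0$ for $v\in C_c^\infty(\Omega)$.

\begin{theorem}\label{linear}
If $N$ is large enough, then $T:H^{-1/2}\to L^2(\mcg)$ is bounded, and
\[
\inf_{v\in C_c^\infty(\Omega)}\|u-Dv\|_{-1/2}\leq C\|Tu\|_{L^2(\mcg)},\qquad u\in H^{-1/2}.
\]
\end{theorem}

\section{The case of the flat model}\label{model}

We first prove a localized form of Theorem \ref{linear} for $\nabla^\alpha$. Let $\mco\subset S^{n-1}$ be the $1/(2A)$-neighborhood of the unit circle of $\Pi$, so that $\alpha[\omega]\geq1/A$ on $\mco$. The limit of $T$ in the chart is, up to normalization,
\[
T_0u(Z,\omega)=\int_\R e^{-\alpha[\omega]s^2/2}\,u\big(Z_0+\tfrac12\alpha[\omega]s^2,Z'+s\omega\big)\big[(\alpha[\omega]s,\omega)\big]\,ds .
\]
The limit of $D$ is $D_0=e^{Z_0}d^se^{-Z_0}$, formed with $\nabla^\alpha$.

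\begin{prop}\label{flat}
Let $L\geq1$, and let $u\in H^{-1/2}(\R^{n+1})$ be supported in $|Z|\leq L$. There is a one-form $v$ supported in $|Z|\leq2L$ such that $\|v\|_{1/2}\leq C\|u\|_{-1/2}$ and
\[
\|u-D_0v\|_{-1/2}\leq C\|T_0u\|_{L^2(\{|Z|\leq2L\}\times\mco)}+CL^{-1}\|u\|_{-1/2}.
\]
The constant $C$ does not depend on $L$.
\end{prop}
\begin{proof}
Let $\zeta=(\xi,\eta)$ be dual to $Z$, and put $\mu=1-i\xi$. The symbol $\mathsf D$ of $D_0$ is given by
\[
(\mathsf Dv)_{00}=-\mu v_0,\quad (\mathsf Dv)_{0j}=\tfrac12(i\eta_jv_0-\mu v_j),\quad
(\mathsf Dv)_{jk}=\tfrac i2(\eta_jv_k+\eta_kv_j)+\alpha_{jk}v_0 .
\]
A Gaussian integral shows that $T_0$ is the Fourier multiplier
\begin{equation}\label{mult}
\mathsf T(\zeta,\omega)U=\Big(\frac{2\pi}{\mu\alpha[\omega]}\Big)^{1/2}
e^{-\frac{(\eta\cdot\omega)^2}{2\mu\alpha[\omega]}}
\Big(U\Big[\Big(\frac{i\eta\cdot\omega}{\mu},\omega\Big)\Big]+\frac{\alpha[\omega]}{\mu}U_{00}\Big).
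\end{equation}
The exponential has modulus $\exp(-(\eta\cdot\omega)^2/(2|\mu|^2\alpha[\omega]))$. We claim that for each symmetric matrix $U$ there is a vector $v$, linear in $U$ and measurable in $\zeta$, such that $W=U-\mathsf Dv$ satisfies
\begin{equation}\label{symbol}
|v|\leq C\langle\zeta\rangle^{-1}|U|,\qquad |W|^2\leq C\langle\zeta\rangle\int_\mco|\mathsf T(\zeta,\omega)W|^2d\omega .
\end{equation}

Suppose first that $|\eta|\geq\Lambda|\mu|$, with $\Lambda$ large, and rotate so that $\eta=|\eta|e_1$. The map $v\mapsto((\mathsf Dv)_{1j})_{0\leq j\leq n}$ is $|\eta|$ times a fixed invertible diagonal matrix, plus $O(|\mu|)$. So we can arrange $W_{1j}=0$ for all $j$, with $v$ as in \eqref{symbol}. Since $\Pi$ has dimension two, it contains a unit vector $\omega_*\perp\eta$. Consider the directions
\[
\omega=\Big(\frac{\sigma|\mu|}{|\eta|},\Big(1-\frac{\sigma^2|\mu|^2}{|\eta|^2}\Big)^{1/2}\omega'\Big),\qquad
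|\sigma|\leq1,\quad \omega'\in S^{n-2},\quad |\omega'-\omega_*|\leq\frac1{4A}.
\]
They lie in $\mco$. On this set the exponential in \eqref{mult} is bounded below in modulus, and $d\omega$ is comparable to $|\mu||\eta|^{-1}d\sigma\,d\omega'$. The last factor of \eqref{mult}, applied to $W$, is
\[
-\sigma^2\frac{|\mu|^2}{\mu^2}W_{00}+2i\sigma\frac{|\mu|}{\mu}\sum_{j\geq2}W_{0j}\omega'_j
+\Big(\sum_{j,k\geq2}W_{jk}\omega_j'\omega_k'+\frac{\alpha[\omega']}\mu W_{00}\Big)+O\Big(\frac{|W|}\Lambda\Big).
\]
The $L^2$ norm of the main part controls its three coefficients as a polynomial in $\sigma$. These control, in turn, $W_{00}$, the $W_{0j}$ and the $W_{jk}$, because a linear or quadratic form is determined by its values on a spherical cap. This proves \eqref{symbol} if $\Lambda$ is fixed large enough.

If $|\eta|\leq\Lambda|\mu|$, take $v_0=-U_{00}/\mu$ and $v_j=(i\eta_jv_0-2U_{0j})/\mu$. Then $W_{00}=W_{0j}=0$, so $|\mathsf TW|\geq c|\mu|^{-1/2}|W[(0,\omega)]|$ on $\mco$. Again \eqref{symbol} follows.

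Since $\mathsf T\mathsf D=0$, Plancherel's theorem gives a one-form $v'$ with
\[
\|v'\|_{1/2}\leq C\|u\|_{-1/2},\qquad \|u-D_0v'\|_{-1/2}\leq C\|T_0u\|_{L^2(\R^{n+1}\times\mco)}.
\]
Let $\chi=\chi_1(Z/L)$, where $\chi_1=1$ near $|Z|\leq1$ and $\chi_1$ is supported in $|Z|\leq2$. Put $v=\chi v'$. Then $u-D_0v$ differs from $\chi(u-D_0v')$ by the symmetric product of $d\chi$ and $v'$, whose norm is at most $CL^{-1}\|u\|_{-1/2}$.

It remains to bound $(1-\chi)T_0u=[T_0,\chi]u$. By \eqref{mult}, both $\mathsf T$ and $\p_\zeta\mathsf T$ are bounded by $C|\mu|^{-1/2}\exp(-c(\eta\cdot\omega)^2/|\mu|^2)$. Their norms in $L^2(\mco)$ are therefore $O(\langle\zeta\rangle^{-1/2})$. Hence $[T_0,e^{ik\cdot Z}]:H^{-1/2}\to L^2$ has norm at most $C|k|\langle k\rangle^{1/2}$. Writing $\chi$ as a Fourier integral gives $\|[T_0,\chi]\|\leq C/L$.
\end{proof}

\section{The weighted estimate for a general connection}\label{general}

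We pass from the model to Theorem \ref{linear} with the help of two lemmas. The first is a form of the familiar fact that the normal operator of an X-ray transform without conjugate points has order $-1$; compare \cite{SU}.

\begin{lemma}\label{normal}
Let $\gamma_q(s)$ be a smooth family of geodesics of a connection close to $\nabla^\alpha$, where $q$ ranges over a manifold with a smooth measure. Let
\[
\mathcal Ju(q)=\int\beta(q,s)\,u[\gamma_q'(s)]\,ds,\qquad\beta\in C_c^\infty .
\]
Suppose that $(q,s)\mapsto(\gamma_q(s),\gamma_q'(s)/|\gamma_q'(s)|)\in\R^{n+1}\times S^n$ is a submersion on the support of $\beta$. Then $\mathcal J^*\mathcal J:H^{-1/2}\to H^{1/2}$ is bounded. It depends continuously in norm on the connection, the family, the measure and $\beta$, in the $C^\infty$ topology with fixed supports.
\end{lemma}
\begin{proof}
Expand $\|\mathcal Ju\|^2$ and integrate over the fibers of the submersion. This gives
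\[
\mathcal J^*\mathcal Ju(Z)=\int_{S^n}\int_\R\tilde\beta(Z,\theta,s)\,u(\exp_Zs\theta)\,ds\,d\theta ,
\]
with a smooth compactly supported matrix $\tilde\beta$. The exponential map of $\nabla^\alpha$ is a global diffeomorphism, so that of a nearby connection is a diffeomorphism on the relevant compact set. The kernel is thus $|Z-\tilde Z|^{-n}$ times a smooth compactly supported function of $Z$ and of the polar coordinates of $\tilde Z-Z$. This function depends continuously on the data. Such a kernel defines a pseudodifferential operator of order $-1$, whose norm is bounded by finitely many derivatives of the function.
\end{proof}

The second lemma controls the parts of a geodesic that are far from $\gamma(0)$. Fix a small $r_0$. Choose points $z_k$ and a partition of unity $\vartheta_k$, bounded in $C^1$, with $\vartheta_k$ supported in the cell $B_k=\{|Z|<r_0\}$ of the chart at $z_k$. We may assume that the doubled cells $B_k'$ have bounded overlap. If $\gamma\in\mcg$ meets $B_k$, put $\ell_k=2+\Phi(z_k)-\Phi(\gamma(0))\geq1$.

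\begin{lemma}\label{tails}
Let $N$ be large. If $\gamma$ meets $B_k$, then $d_G(\gamma(0),z_k)\leq C\ell_k^4$. For tensors $u_k$ supported in $B_k$,
\[
\Big\|\sum_k\ell_k^4\,|Tu_k|\Big\|_{L^2(\mcg)}^2\leq C\sum_k\|u_k\|_{-1/2}^2 .
\]
In particular $T:H^{-1/2}\to L^2(\mcg)$ is bounded, uniformly in $N$.
\end{lemma}
\begin{proof}
Let $h_0=h(\gamma(0))$ and $\ell=1+\Phi(\gamma(t))-\Phi(\gamma(0))$. By \eqref{slow}, $h$ stays within a factor $C\ell^2$ of $h_0$ between the times $0$ and $t$. Since $d\phi=h\,d\Phi$, condition (A3) gives
\[
\min(t^2,|t|)\leq C\big(\phi(\gamma(t))-\phi(\gamma(0))\big)\leq C\min(h_0\ell^3,\ell/N).
\]
Also $|\frac d{dt}\phi(\gamma(t))|\leq C|t|$. It follows that
\begin{equation}\label{poly}
\begin{gathered}
|t|\leq Ch_0^{1/2}\ell^3,\qquad |t|\leq C+C\ell/N,\\
|\dot\gamma(t)|_G\leq Ch_0^{-1/2}\ell^5,\qquad \operatorname{length}_G\big(\gamma|_{[0,t]}\big)\leq C\ell^4 .
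\end{gathered}
\end{equation}
This proves the first assertion.

Call a component of $\gamma^{-1}(B_k')$ a \emph{visit} if $\gamma$ meets $B_k$ during it. As $r_0$ is small, geodesics in $|Z|<10r_0$ are nearly straight, so a visit has $G$-length between $r_0$ and $5r_0$. By \eqref{poly} and bounded overlap, there are at most $C\ell^4$ visits with $\ell_k\leq\ell$. Hence the sum of $\ell_k^{-5}$ over all visits is bounded.

Let $(Z,\theta)$ be the position and unit direction at any time of a visit. The integral of $e^{-Z_0}u_k[\dot\gamma]$ over the visit equals $|\dot Z|\,\mathcal J_ku_k(Z,\theta)$. Here $\mathcal J_k$ integrates $e^{-Z_0}u_k$ along $s\mapsto\exp_Zs\theta$, with a cutoff that equals $1$ for $|s|\leq5r_0$ and vanishes for $|s|\geq6r_0$. By Lemma \ref{normal}, $\mathcal J_k:H^{-1/2}\to L^2(B_k'\times S^n)$ is uniformly bounded. Apply the Cauchy--Schwarz inequality to the sum over visits, and average each term with respect to $G$-arclength along its visit. With $h_k=h(z_k)$, \eqref{slow} and \eqref{poly} give
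\begin{equation}\label{visits}
\Big(\sum_k\ell_k^4|Tu_k|\Big)^2\leq C\sum_{\text{visits}}\ell_k^Ce^{-2\ell_k}h_k^{-(n+3)/2}\int_{\text{visit}}|\mathcal J_ku_k|^2\,dt .
\end{equation}

The map $(z,\omega,t)\mapsto(\gamma(t),v)$, where $v=\dot\gamma/|\dot\gamma|$, is injective, because $\phi$ has only one critical point on $\gamma$. The reparametrized geodesic flow on the $\hat g$-unit sphere bundle has bounded divergence, and it crosses $\mcg$ with uniform transversality. So the image of $dz\,d\omega\,dt$ is at most $Ce^{C|t|}$ times the standard measure of that bundle. The ratio of the volume forms of $\hat g$ and $G$ is comparable to $h^{1+n/2}$. In the chart the standard measure is therefore comparable to $h_k^{n+2}|v|_G^{n+1}dZ\,d\theta$. By \eqref{poly}, on a visit
\[
dz\,d\omega\,dt\leq C\ell_k^Ce^{C\ell_k/N}h_k^{(n+3)/2}\,dZ\,d\theta .
\]
Integrate \eqref{visits} over $\mcg$. The powers of $h_k$ cancel, and $\ell_k^Ce^{(C/N-2)\ell_k}$ is bounded for large $N$. This proves the estimate. The last assertion follows from it and \eqref{orth}, with $u_k=\vartheta_ku$.
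\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
We choose $L$ large first and $N$ afterwards. The constants $C$ depend on neither. By Lemma \ref{charts} there is a partition of unity $\chi_j$ with $|d\chi_j|_G\leq C/L$, where $\chi_j$ is supported in the ball $|Z|\leq L$ of some chart, and the balls $|Z|\leq3L$ have bounded overlap. Put $u_j=\chi_ju$. At $(z,\omega)\in\mcg$,
\[
Tu_j=\chi_j(z)Tu+T\Big(\sum_k(\chi_j-\chi_j(z_k))\vartheta_ku\Big)+\sum_k(\chi_j(z_k)-\chi_j(z))\,T(\vartheta_ku).
\]
On $B_k'$ the function $\chi_j-\chi_j(z_k)$ is $O(1/L)$ in $C^1$, and it vanishes for all but boundedly many $j$. Moreover $\sum_j|\chi_j(z_k)-\chi_j(z)|^2\leq CL^{-2}\ell_k^8$ when $\gamma$ meets $B_k$. Lemma \ref{tails} and \eqref{orth} give
\begin{equation}\label{ims}
\sum_j\|Tu_j\|^2\leq C\|Tu\|^2+CL^{-2}\|u\|_{-1/2}^2 .
\end{equation}

In the $j$-th chart take a cutoff $0\leq\beta(Z,\omega)\leq1$ equal to $1$ on $\{|Z|\leq2L\}\times\mco$. We choose it supported where $|Z|<3L$ and $\omega$ is within $2/(3A)$ of the unit circle of $\Pi$. For large $N$ its support lies in $\mcg$, by (A2). Parametrize these geodesics by $s=h_0^{-1/2}t$. By Lemma \ref{charts} they converge to the parabolas in the definition of $T_0$. They satisfy $Z_0>L$ after a bounded time $|s|$, and by (A3) they do not return to the support of $u_j$.

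The change of parameter contributes $h_0^{-1/2}$ to $Tu_j$, and $dz$ is comparable to $h_0^{1+n/2}dZ$. So the powers of $h_0$ cancel in $|Tu_j|^2dz\,d\omega$. The submersion condition of Lemma \ref{normal} holds because $\alpha[\omega]>0$. Since $(\alpha,\Pi)$ ranges over a compact set, that lemma yields
\[
\|\beta T_0u_j\|^2\leq C\|Tu_j\|^2+o(1)\|u_j\|_{-1/2}^2\qquad(N\to\infty),
\]
uniformly in $j$.

Let $v_j$ be given by Proposition \ref{flat} for $u_j$, and put $v=\sum v_j$. The operator $D-D_0$ has order zero, and its coefficients tend to zero on $|Z|\leq3L$. By \eqref{orth} and \eqref{ims}, $v\in H^{1/2}$ and
\[
\|u-Dv\|_{-1/2}\leq C\|Tu\|+\big(CL^{-1}+o(1)\big)\|u\|_{-1/2}\leq C\|Tu\|+\tfrac12\|u\|_{-1/2}.
\]
Apply this to $u-Dv'$, which has the same image under $T$ as $u$, and take the infimum over $v'\in H^{1/2}$. The last term is absorbed. The theorem follows because $C_c^\infty$ is dense in $H^{1/2}$.
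\end{proof}

\section{Tensors with quadratically small X-ray transform}

We now show that a small tensor in a geodesic gauge vanishes if its X-ray transform is of higher order than the tensor itself. Each use of Theorem \ref{linear} loses derivatives and a piece of the domain. The higher order makes up for both.

Assume that (A1)--(A3) hold for $\phi-c$, $0\leq c\leq1$, with the same constants, and let $\Omega_c$ and $\mcg_c$ be the corresponding sets. Let $f$ be a symmetric $2$-tensor on $M_0$, which vanishes for $\phi\geq2$ if $J=(0,3)$. Put
\[
m(c)=\sup_{\Omega_c}\big(|f|+|\hat\nabla f|\big).
\]
We assume:
\begin{enumerate}
\item[(B1)] There is a vector field $V$ on $M_0$ with $\nabla_VV=0$, $V\phi\geq1/A$ and $f(V,\cdot)=0$. Both $V$ and $f$ are bounded together with all covariant derivatives.
\item[(B2)] The tensor $f$ is integrable along each $\gamma\in\mcg_c$. For every $N$ we have $e^{N\phi}f\in L^2(\Omega_0,\hat g)$ and $\|e^{N\phi(z)}If\|_{L^2(\mcg_c)}\leq C_Nm(c)^{7/4}$.
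\end{enumerate}

\begin{prop}\label{iterate}
There is $m_0>0$, depending only on the constants in these assumptions, such that $m(0)\leq m_0$ implies $f=0$ on $\Omega_1$.
\end{prop}
\begin{proof}
Let $0\leq c<c+\delta\leq1$, and write $m=m(c)$. We may assume $0<m\leq1$. Form $\Phi$, $h$ and $G$ with $\phi-c$, and let $u=e^\Phi f$. For each $k$ we have $e^\Phi h^{-k}\leq C_{k,N}e^{N\phi}$ on $\Omega_c$ if $J=(0,\infty)$, and on $\Omega_c\cap\{\phi\leq2\}$ if $J=(0,3)$. So $u\in L^2(\Omega_c,G)$. Approximation by cutoffs shows that $Tu$ is given by its defining integral, and $\|Tu\|\leq C_Nm^{7/4}$.

Let $z\in\Omega_{c+\delta}\cap\operatorname{supp}f$. Let $Q^{ij}$ be a smooth symmetric tensor density supported in a ball $B(z,\delta/C)$ on which $|\phi-\phi(z)|\leq\delta/2$. Solve in succession the transport equations
\[
\nabla_i(V^iW^j)+W^i\nabla_iV^j=-\nabla_iQ^{ij},\qquad \nabla_i(\sigma V^i)=-\nabla_iW^i ,
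\]
with $W$ and $\sigma$ supported in the forward flow-out of $\operatorname{supp}Q$ under $V$. Since $\nabla_VV=0$, the density
\[
\tilde Q=Q+V\otimes W+W\otimes V+\sigma V\otimes V
\]
is divergence free. It therefore annihilates $d^s(e^{-\Phi}v)$ for all $v\in C_c^\infty(\Omega_c)$. By (B1), $\langle f,\tilde Q\rangle=\langle f,Q\rangle$ pointwise. Hence
\[
\int\langle f,Q\rangle=\int\langle u-Dv,e^{-\Phi}\tilde Q\rangle .
\]

By Gronwall's inequality, $\tilde Q$ and its first derivatives are at most $Ce^{Ct}\|Q\|_{C^3}$ at flow time $t$. The flow-out up to time $t$ has volume at most $Ce^{Ct}$. These constants do not depend on $N$. On the flow-out we have $\phi-c\geq\delta/2+t/A$, and so $e^{-\Phi}h^{-k}\leq e^{C_{k,N}/\delta}e^{-Nt/A}$. We now fix $N$ large. Then $\|e^{-\Phi}\tilde Q\|_1\leq e^{C/\delta}\|Q\|_{C^3}$, and Theorem \ref{linear} gives
\[
\Big|\int\langle f,Q\rangle\Big|\leq e^{C/\delta}m^{7/4}\|Q\|_{C^3}.
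\]

In normal coordinates at $z$, take the components of $Q$ to be a mollifier of width $\varrho$, or a first derivative of one, whose moments of orders $1,\dots,k$ vanish. By Taylor's formula,
\[
|f(z)|+|\hat\nabla f(z)|\leq C_ke^{C/\delta}m^{7/4}\varrho^{-n-5}+C_k\varrho^k .
\]
With $\varrho=C^{-1}\delta m^{1/(4n+20)}$ and $k=6n+30$ we obtain
\[
m(c+\delta)\leq e^{C/\delta}m(c)^{3/2}.
\]
Let $c_0=0$ and $c_j=c_{j-1}+1/(2j^2)$, so that $c_j<1$ for all $j$. By induction,
\[
\log m(c_j)\leq\Big(\frac32\Big)^j\Big(\log m_0+2C\sum_{i\geq1}i^2\Big(\frac23\Big)^i\Big).
\]
If $m_0$ is small, the right side tends to $-\infty$. Thus $m(1)=0$.
\end{proof}

\section{Rigidity near infinity}

In this section we prove Theorem \ref{local}. We keep the notation of Section 2, and improve the adapted coordinates on $X_2$ in two steps. By Lemma \ref{flow} this does not affect the lens data. The first step is the analogue of \cite[Theorem 2]{GGSU}.

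\begin{lemma}\label{jets}
The adapted coordinates on $X_2$ can be chosen so that $\bar f=O(x^\infty)$ near $p$.
\end{lemma}
\begin{proof}
Suppose that $\bar f=x^kf_k(y)+O(x^{k+1})$ for $|y|<\eps_0$, with $k\geq1$. Pulling back $g_2$ by $(x,y)\mapsto(x+x^{k+1}\lambda(y),y+x^{k+1}\nu(y))$ adds
\[
2k\lambda a^2dx^2+2(k+1)g_\p(\nu,dy)\,dx-2\lambda g_\p
\]
to $f_k$. We may therefore assume that $f_k(\p_x,\cdot)=0$.

Consider the short geodesics with $\gamma(0)=(b,y_0)$ and a fixed direction $\omega$ tangent to the boundary. As $b\to0$ their dilations converge to a geodesic of $x^{-2}\bar g_1(0,y_0)$, which lies in the plane spanned by $\p_x$ and $\omega$. By \eqref{short} and dominated convergence, $b^{-k}If(\gamma)$ tends to a positive multiple of $f_k(y_0)[\omega]$. On the other hand, $If(\gamma)=O(b^{2k})$ by Lemma \ref{quad}. So $f_k(y_0)$ vanishes on an open set of directions, and $f_k=0$. Induction and Borel's lemma finish the proof.
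\end{proof}

\begin{lemma}\label{gauge}
Near $p$ there is a $g_1$-geodesic vector field $V$, bounded with all covariant derivatives with respect to $\hat g$, such that $|V+\kappa x\p_x|_{\hat g}=O(x|\log x|)$. The coordinates in Lemma \ref{jets} can be chosen so that $f(V,\cdot)=0$.
\end{lemma}
\begin{proof}
For each $g_i$ consider the geodesics with limits $(y_+,\eta_+,\tau_+)=(Y,0,0)$. The corresponding solutions of \eqref{ode} stay bounded under any number of applications of $x\p_x$ and $\p_Y$. They satisfy $y=Y+O(x^2\log x)$ and $\teta,\tau=O(x)$, also after these differentiations. They therefore foliate a neighborhood of $p$. Their velocity field $V_i=x\bar g_i^{-1}(-E_i,\theta)$ has the stated bounds, and we put $V=V_1$.

Regard the parameters as functions $(t_i,Y_i)$ of $(x,y)$. By the method of characteristics, $\tau$ solves $\p_x\tau+K_i(x,y,\p_y\tau)=0$, with $\p_y\tau=\teta$. Undoing the shift, this says that $dt_i=g_i(V_i,\cdot)$. Define $\Psi$ by $(t_2,Y_2)\circ\Psi=(t_1,Y_1)$. Then $\Psi_*V_1=V_2$, and
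\[
(\Psi^*g_2)(V,\cdot)=dt_1=g_1(V,\cdot).
\]

It remains to see that $\Psi=\operatorname{id}+O(x^\infty)$. The difference $K_1-K_2$ is $O(x^\infty)$ with all derivatives. By Gronwall's inequality the same is true of $t_1-t_2$ and $Y_1-Y_2$. The maps $\Theta_i=(e^{-\kappa(Y_i)t_i},Y_i)$ are $C^1$ up to $x=0$, where their differential is the identity, and their derivatives of order $j$ are $O(x^{-j})$. Hence $\Psi=\Theta_2^{-1}\circ\Theta_1$ differs from the identity by $O(x^\infty)$ with all derivatives. In particular it is smooth up to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We use the coordinates of Lemma \ref{gauge}. We apply Proposition \ref{iterate} with the hyperbolic metric $\hat g$, the Levi-Civita connection $\nabla$ of $g_1$, $J=(0,\infty)$, and
\[
\phi=\log\frac{R^2-|y|^2}{x},\qquad M_0=\{\phi>-2\}.
\]
Here $|y|$ is the Euclidean norm and $R$ is small. On $M_0$ we have $x\leq e^2(R^2-|y|^2)$. Therefore $d\phi=-dx/x+O(R)$, together with all covariant derivatives. This gives (A1) and, with Lemma \ref{gauge}, (B1). Let $\mcg_c$ consist of the directions tangent to the level sets that make an angle less than $\eps_0$ with $\Pi$. Then (A2) holds for the projection of $\Pi$ to $\ker d\phi$. Up to a bounded change of speed these geodesics are short, so (A3) follows from \eqref{short}.

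If $\gamma\in\mcg_c$, then $\gamma\subset\Omega_c$ and $x\leq2b$ on $\gamma$. Since $f=O(x^\infty)$, Lemma \ref{quad} gives, for every $k$,
\[
|If(\gamma)|\leq C\sup_\gamma x^{-4}\big(|f|+|\hat\nabla f|\big)^2\leq C_k\,m(c)^{7/4}\,b^k .
\]
At $\gamma(0)$ we have $e^{\phi}\leq1/b$, and the density of the volume form is $b^{-n-1}$. Thus (B2) holds. All constants are independent of $R$, while $m(0)\to0$ as $R\to0$. For small $R$ we conclude that $f=0$ on $\Omega_1=\{0<ex<R^2-|y|^2\}$. So the two metrics agree near $p$ in these coordinates.
\end{proof}

\section{Rigidity in swept regions}

To prove Theorem \ref{global} we have to cross a hypersurface in the interior. The next result does this in any signature. The local theorem of \cite{SUV2} requires convexity in all directions, while here two directions are enough.

\begin{theorem}\label{interior}
Let $g_1,g_2$ be pseudo-Riemannian metrics near $0\in\R^{n+1}$, $n\geq2$, which agree on $\{\psi\leq0\}$, where $\psi(0)=0$ and $d\psi(0)\neq0$. Let $\nabla^2\psi$ be negative definite on a $2$-plane $\Pi\subset\ker d\psi(0)$. Suppose that for each small $t_0>0$ the following holds for all $g_1$-geodesics $\gamma$ with $(\gamma(0),\dot\gamma(0))$ close enough to the unit circle of $\Pi$: the $g_2$-geodesic $\tilde\gamma$ with the same position and velocity at time $-t_0$ satisfies $\tilde\gamma(t_0)=\gamma(t_0)$. Then $\Psi^*g_2=g_1$ near $0$, for a local diffeomorphism $\Psi$ equal to the identity on $\{\psi\leq0\}$.
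\end{theorem}
\begin{proof}
Choose $\beta>0$ so small that the Hessian of $\psi+\beta|z|^2$ is still negative definite on $\Pi$. Parametrize its zero set $\Sigma\subset\{\psi\leq0\}$ by $y\in\R^n$, isometrically at $0$, and fix a vector $\nu$ with $d\psi(\nu)<0$. For each metric use $(s,y)\mapsto\exp_y(s\nu)$ as coordinates. The two systems agree on $\{\psi\leq0\}$, so the hypotheses are preserved. We show that in these coordinates $f=g_2-g_1$ vanishes near $0$.

The support of $f$ lies in $\{s\leq-\beta'|y|^2\}$ for some $\beta'>0$. Both metrics satisfy $\p_sg_{ss}=0$ and $\p_sg_{sj}=\ha\p_jg_{ss}$, so $f(\p_s,\cdot)=0$. The form $\alpha=\nabla^2s|_{T_0\Sigma}$ is positive definite on $\Pi$. Fix $t_0$ so small that $s$ is strictly convex along the geodesics in the hypothesis, for $|t|\leq t_0$.

For such a geodesic put $\eps=\sup_\gamma(|f|+|\p f|)$. By Gronwall's inequality, $\gamma-\tilde\gamma=O(\eps)$ in $C^1$. The two curves have the same endpoints, and $g_2[\dot{\tilde\gamma}]=g_1[\dot\gamma]$. Expanding the energy as in Lemma \ref{quad} gives
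\begin{equation}\label{quad2}
|If(\gamma)|\leq C\eps^2 .
\end{equation}

Now rescale by $s=R^2(\phi-2)$ and $y=RY$. Let $\hat g$ be the Euclidean metric in $(\phi,Y)$, $M_0=\{-1<\phi<5\}$ and $J=(0,3)$. The support of $f$ in $M_0$ lies in the bounded set $\{-1<\phi\leq2-\beta'|Y|^2\}$. As $R\to0$, the Christoffel symbols of $g_1$ converge locally in $C^\infty$ to those of $\nabla^\alpha$. With a fixed cutoff, define a connection $\nabla$ that equals the connection of $g_1$ on a large ball and $\nabla^\alpha$ outside a larger one. Then $V=\p_\phi$ satisfies $\nabla_VV=0$. Let $\mcg_c$ consist of the directions within a small fixed angle of $\Pi$. For small $R$ its geodesics are close to parabolas, and (A1)--(A3) hold uniformly.

A geodesic of $\mcg_c$ that meets $\operatorname{supp}f$ stays in the large ball. After a change of speed it is thus part of a geodesic to which \eqref{quad2} applies. By the convexity of $s$, the rest of that geodesic misses $\operatorname{supp}f$. In the new coordinates we get $|If|\leq CR^{-k}m(c)^2$ on $\mcg_c$, for a fixed $k$. The tensor $R^{-k}f$ satisfies the same inequality without the factor $R^{-k}$. It tends to zero in $C^\infty(M_0)$ as $R\to0$, because $f$ vanishes to infinite order at $0$. So Proposition \ref{iterate} applies to it for small $R$. Hence $f=0$ for $\phi>1$, that is, for $s>-R^2$.
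\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Theorem \ref{local} gives an isometry near each point of $U\cap\p X_1$. These isometries preserve the limits \eqref{limits}, and the geodesics with limits $(Y,0,0)$ fill a neighborhood of the boundary. So they fit together to an isometry $\Psi_0$ near $U\cap\p X_1$.

Call $c\in[0,c_*]$ \emph{good} if there is a local isometry $\Psi$ from $U_c=\{\psi<c\}$ to $X_2$ which agrees with $\Psi_0$ near $U_c\cap\p X_1$. Such a map is unique, because by (b) every component of $U_c$ meets the boundary. Hence the supremum of good values is good. As $0$ is good, it is enough to show that any good $c<c_*$ can be increased.

We extend $\Psi$ to a neighborhood of each point $z_0$ with $\psi(z_0)=c$. If $z_0\in\p X_1$, we use $\Psi_0$. It agrees with $\Psi$ near $z_0$, since $\p_x\psi>0$ and so nearby points of $U_c$ are joined to the boundary by short segments in $U_c$.

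Let $z_0$ be an interior point. If $\gamma$ is matched by $\tilde\gamma$, parametrized with the same $\tau_\pm$, then Lemma \ref{flow} shows that
\begin{equation}\label{rays}
\tilde\gamma=\Psi\circ\gamma\quad\text{on every half-line whose image under $\gamma$ has closure in $U_c$.}
\end{equation}
We first show that $\Psi$ is smooth up to $\{\psi=c\}$ near $z_0$. Take a coordinate ball $B$ about $z_0$ in which $B\cap U_c$ is a half-ball, and a frame field $e$ on $B$. A local isometry preserves the solder and connection forms, which together trivialize the tangent bundle of the frame bundle. So $\tilde e=\Psi_*e$ solves a system $\p_j\tilde e=\mathcal V_j(z,\tilde e)$ on $B\cap U_c$, where $\mathcal V_j$ is smooth for all $z\in B$ and all frames over the interior of $X_2$.

Let $\gamma$ be tangent to $\Pi_{z_0}$ at $z_0$. By (b) and \eqref{rays}, and because $\Psi$ commutes with parallel transport, $\tilde e(\gamma(t))$ converges as $t\uparrow0$ to a frame at $\tilde\gamma(0)$. Integrating the system along segments that start at $\gamma(t)$, we see that $\tilde e$ maps a smaller half-ball into a compact set. Differentiating the system then bounds all derivatives of $\tilde e$ there. Hence $\Psi$ extends from this half-ball to a diffeomorphism of a neighborhood of $z_0$ onto its image.

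Pull $g_2$ back by this diffeomorphism. The result agrees with $g_1$ on $\{\psi\leq c\}$. Fix a small $t_0$. By (b), Lemma \ref{flow} and compactness, every geodesic with initial vector near the unit circle of $\Pi_{z_0}$ is anchored, has closure in $U$, and has both half-lines $|t|\geq t_0$ as in \eqref{rays}. So the hypotheses of Theorem \ref{interior} hold for $\psi-c$, and $\Psi$ extends as an isometry to a neighborhood of $z_0$.

The germ of the extension at a point of $\{\psi=c\}$ is determined by $\Psi$ in the interior and by $\Psi_0$ on the boundary. These germs are therefore compatible, and they define a local isometry on a neighborhood of the compact set $\{\psi\leq c\}$. Since $\psi$ is proper, this neighborhood contains $U_{c'}$ for some $c'>c$. Thus $c'$ is good.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bh}]
Take $\psi=(r-r_h)^{-1}+\mathsf t^2$, and let $\Pi_z$ be any $2$-plane tangent to the sphere $S^{n-1}$. The function $\psi:X\to[0,\infty)$ is proper, and $\p_\rho\psi>0$. For $g_{\mathsf m}$, a geodesic tangent to $\Pi_z$ has constant $\mathsf t$ and satisfies
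\[
\dot r^2=P(r)\big(1-r(z)^2/r^2\big),\qquad \ddot r(0)=P(r(z))/r(z)>0 .
\]
So $r$ increases to infinity in both directions. The momentum $\eta$ stays bounded, and the geodesic is anchored by \eqref{ode}. This proves (a) and (b) for $g_{\mathsf m}$.

Suppose that $\mathcal K\subset\{r_1<r<r_2,\ |\mathsf t|<\mathsf t_1\}$, with $r_1>r_h$. The perturbation affects only the points $z$ with $r(z)\leq r_2$ and $|\mathsf t(z)|\leq\mathsf t_1$. Choose $\delta>0$ with $\delta^{-1}>(r_1-r_h)^{-1}+\mathsf t_1^2+1$. The affected points with $r(z)\geq r_h+\delta$ form a compact set. On it (a) persists under small perturbations, and it implies (b) for small $|t|$. For the remaining times (b) persists by Lemma \ref{flow}. If $r(z)<r_h+\delta$, each half of the geodesic is unperturbed until it reaches $r=r_1$. Its velocity there lies in a compact set of vectors whose unperturbed rays reach infinity with $r$ increasing. For a small perturbation the rest of the ray still reaches infinity, and on its closure $\psi<\delta^{-1}<\psi(z)$. Hence $X$ is swept for $g_1$.
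\end{proof}

\end{document}
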